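\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\title{Failure of the Product Formula for the Displacement Energy of Star-Shaped Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The displacement energy of a product is at most the smaller of the displacement energies of its factors. We study whether equality holds for subsets of the standard symplectic space. We show that it fails by a factor proportional to the dimension, even for star-shaped domains with smooth boundary. More generally, one can prescribe which sub-products of a family of star-shaped domains are expensive to displace and which are cheap, subject only to the obvious monotonicity.

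Our main tool is a lower bound for the displacement energy of a thin tube in terms of the powers of the Euler class of its thin directions. In our examples these classes are torsion. They have high non-zero powers on each factor, while the bundle of thin directions of the product has a nowhere-zero section. This section gives an explicit cheap displacement.
\end{abstract}

\maketitle

\section{Introduction}

Let $F:[0,1]\times\R^{2n}\to\R$ be a smooth compactly supported Hamiltonian, and let $\varphi_F$ be the time-one map of its flow. The \textit{displacement energy} of a compact set $A\subset\R^{2n}$, introduced by Hofer~\cite{Ho90}, is
$$e(A)=\inf\{\|F\| : \varphi_F(A)\cap A=\emptyset\},\qquad \|F\|=\int_0^1(\max F_t-\min F_t)\,dt.$$
To displace a product it is enough to displace one of its factors. Hence $e(A\times A')\le\min\{e(A),e(A')\}$ for compact sets $A\subset\R^{2n}$ and $A'\subset\R^{2n'}$. This paper asks whether one can ever do better.

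\begin{question}\label{q:main}
Is $e(A\times A')=\min\{e(A),e(A')\}$ for all compact subsets $A$ and $A'$ of standard symplectic spaces? Does this hold at least up to a universal constant?
\end{question}

In the language of symplectic capacities, the equality is the \textit{product property}; see the survey of Cieliebak, Hofer, Latschev and Schlenk~\cite{CHLS07}. It holds in the standard examples. By the energy-capacity inequality \cite{HZ94}, it holds whenever the energy of each factor equals its Gromov width, as for ellipsoids and polydiscs. It also holds for products of round circles, see Chekanov~\cite{Ch98}. Moreover, the usual lower bounds for the energy come from homology theories over a field, and these obey a K\"unneth formula. We know of no published proof of the equality in general, and of no published counterexample.

We answer both parts of Question~\ref{q:main} in the negative. By a \textit{star-shaped domain} we mean a compact neighborhood of the origin whose boundary is smooth and transverse to the radial vector field.

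\begin{theorem}\label{t:two}
Let $C\ge1$ and $n\ge16C+6$ be integers. There are star-shaped domains $U,V\subset\R^{2n}$ such that
$$e(U)>C,\qquad e(V)>C,\qquad e(U\times V)<1.$$
\end{theorem}

With more factors, adding a factor never increases the energy. So the sets of factors whose product is expensive to displace form a simplicial complex. We prove that there is no other restriction.

\begin{theorem}\label{t:many}
Let $\Delta$ be a simplicial complex with vertex set $\{1,\dots,r\}$, and let $C\ge1$ and $n\ge8rC+6$ be integers. There are star-shaped domains $U_1,\dots,U_r\subset\R^{2n}$ such that the following hold for every non-empty $I\subset\{1,\dots,r\}$.
\begin{enumerate}
\item If $I\in\Delta$, then $e\left(\prod_{i\in I}U_i\right)>C$.
\item If $I\notin\Delta$, then $e\left(\prod_{i\in I}U_i\right)<1$.
\end{enumerate}
\end{theorem}

Theorem~\ref{t:two} is the case where $\Delta$ consists of two points. The boundary of a simplex gives a product that is cheap to displace although every proper sub-product is expensive. The dimension in these theorems grows with $C$, and we do not decide whether this is necessary.

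\para{Method of Proof}
The proof has three components, each with a history.

First, we bound the energy from below by a min-max argument. We use Chaperon's broken trajectories~\cite{Cha84} and follow the proofs of the energy-capacity inequality by Viterbo~\cite{Vi92} and Hofer and Zehnder~\cite{HZ94}. This reduces the problem to one about short loops in a subset of $\R^n$. Irie~\cite{Ir14a} has a reduction of this kind for symplectic homology modulo~2. We need other primes too, so we give a direct argument. We then treat the short loops using powers of an Euler class. A Chern class plays a related role in the Floer theory of negative line bundles \cite{Oa08,Ri14}.

Second, we construct a nowhere-zero section of a product of bundles whose Euler classes have coprime orders. The vanishing of a product of torsion obstructions goes back to Pontryagin's examples in dimension theory~\cite{Po30}. To obtain an actual section we use the equivariant maps of degree zero of Conner and Floyd~\cite{CF59}. This step is a known argument in equivariant topology, compare~\cite{Ba92}.

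Third, we turn the section into a function on $\R^n\times\dots\times\R^n$ with small oscillation and large gradient. Viterbo~\cite{Vi00} and Irie~\cite{Ir14b} used such functions to displace disc cotangent bundles. Laudenbach and Sikorav~\cite{LS94} used normal vector fields to displace submanifolds.

\para{Sketch of the Proof of Theorem~\ref{t:two}}
Take a lens space $K$ of dimension $2k-1$ in $\R^n$, and a copy $\xi$ of its standard plane bundle inside the normal bundle. Let $\Omega$ be a neighborhood of $K$ that has radius $\varepsilon$ in the directions of $\xi$ and is much thicker in the other directions. Let $B^n$ be the closed unit ball, and consider $\Omega\times B^n\subset\R^{2n}$.

Mark $k$ equally spaced points on a loop of length a little below $2k\varepsilon$ that starts on $K$. If the $\xi$-coordinates of the marked points vanish, the loop cannot leave $\Omega$. This condition is a section of the sum of $k$ copies of $\xi$. It is homologically essential because the $(k-1)$-st power of the Euler class is non-zero. We deduce that the energy of $\Omega\times B^n$ is at least about $2k\varepsilon$.

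Now do this for the groups $\Z_2$ and $\Z_3$. The product of the two plane bundles has a nowhere-zero section $s$. Pairing $s$ with the thin coordinates gives a function of size about $\varepsilon$ and gradient about $1$. Its flow displaces the product with energy about $8\varepsilon$, whatever $k$ is. Passing to cones makes the sets star-shaped.

\para{Organization of the Paper}
Section~\ref{s:prelim} recalls the discrete action and its min-max value. Section~\ref{s:lower} proves the lower bound for tubes. Section~\ref{s:lens} treats the bundles over lens spaces and their products. Section~\ref{s:main} constructs the domains and proves the main theorems. We close with some open questions.

\section{The Discrete Action and Its Min-Max Value}\label{s:prelim}

The material of this section is standard, see \cite{Cha84,Vi92} and \cite[Chapter~9]{MS17}. We include the short arguments to fix the signs and to show that any field of coefficients can be used.

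\para{Convention}
Points of $\R^{2n}$ are written $(q,p)$, and Hamilton's equations are $\dot q=\partial_pF$, $\dot p=-\partial_qF$. Cohomology is singular, with coefficients in a field $\F$ unless we say otherwise. We write $\Z_a=\Z/a\Z$. We use two elementary facts without further notice: $e(tA)=t^2e(A)$ for $t>0$, and a diffeomorphism that displaces a compact set also displaces a neighborhood of it.

\subsection{Generating Functions}
Call a smooth function $S:\R^{2n}\to\R$ \textit{small} if its Hessian has operator norm at most $1/2$ everywhere. For such a function the equations
\begin{equation}\label{eq:gen}
Q=q+\partial_pS(q,P),\qquad p=P+\partial_qS(q,P)
\end{equation}
define a diffeomorphism $\psi_S:(q,p)\mapsto(Q,P)$. Indeed, the maps $(q,P)\mapsto(q,p)$ and $(q,P)\mapsto(Q,P)$ differ from the identity by contractions. The map $\psi_S$ is the identity outside $\supp S$, and therefore it preserves $\supp S$.

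\begin{lemma}\label{l:break}
Let $F$ be a compactly supported Hamiltonian. There are small compactly supported functions $S_1,\dots,S_L$ such that $\varphi_F=\psi_{S_L}\circ\dots\circ\psi_{S_1}$ and
$$\sum_{j=1}^L(\max S_j-\min S_j)\le\|F\|.$$
\end{lemma}

\begin{proof}
Divide $[0,1]$ into $L$ short intervals $[t_{j-1},t_j]$. For $t$ in the $j$-th interval, the flow $(q,p)\mapsto(Q,P)$ from time $t_{j-1}$ to time $t$ is $C^1$-close to the identity. So $(q,P)$ are global coordinates on its graph. The form $(p-P)\,dq+(Q-q)\,dP$ is closed and compactly supported. Its compactly supported primitive $S^t$ is small and satisfies (\ref{eq:gen}). It also satisfies the Hamilton--Jacobi equation
$$\partial_tS^t(q,P)=F_t(q+\partial_pS^t(q,P),P),\qquad S^{t_{j-1}}=0.$$
Hence the values of $S_j=S^{t_j}$ lie between the integrals of $\min F_t$ and of $\max F_t$ over $[t_{j-1},t_j]$.
\end{proof}

\subsection{The Discrete Action}\label{ss:action}
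Let $S_1,\dots,S_N$, $N\ge2$, be small functions supported in the open cube $(-R/2,R/2)^{2n}$. Extend them periodically with respect to $R\Z^{2n}$. The resulting maps $\psi_{S_j}$ act on each translate of the cube as the original maps act on the cube. The \textit{action} of the sequence is the function
$$\cA=\sum_{j\in\Z_N}\big(S_j(q_j,p_j)-\langle p_j,d_j\rangle\big),\qquad d_j=q_{j+1}-q_j,$$
of the variables $q_j,p_j\in\R^n$. Differentiating, we see that a point is critical if and only if
\begin{equation}\label{eq:crit}
\psi_{S_j}(q_j,p_{j-1})=(q_{j+1},p_j)\quad\text{for all }j\in\Z_N.
\end{equation}

Since $\sum_jd_j=0$, the action is unchanged if we translate all the $q_j$, or all the $p_j$, by one vector of $R\Z^n$. We regard $\cA$ as a function on the quotient $E$ by these translations. Put $T^n=\R^n/R\Z^n$ and $D=n(N-1)$. The coordinates
$$q_N,\qquad p_N,\qquad d=(d_j)_{1\le j<N},\qquad y=(y_j)_{1\le j<N},\quad y_j=p_j-p_N,$$
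identify $E$ with $T^n\times T^n\times\R^D\times\R^D$. In these coordinates
$$\cQ:=-\sum_{j\in\Z_N}\langle p_j,d_j\rangle=-\langle y,d\rangle.$$
Call a smooth function on $E$ \textit{admissible} if its difference with $\cQ$ is bounded and has bounded gradient. Every action is admissible.

\subsection{The Min-Max Value}
For $b>0$ let $E_b=\{\cQ<-b\}$, and let $E'=\{y=d\}$. Shrinking $y-d$ to zero while fixing $y+d$ deformation retracts the pair $(E,E_b)$ onto
$$(E',E'\cap E_b)=T^n\times T^n\times\big(\R^D,\{|d|^2>b\}\big).$$
Therefore $H^{2n+D}(E,E_b)\cong\F$.

\begin{definition}
Let $\cA$ be admissible and let $a\in\R$. Take $b$ so large that $E_b\subset\{\cA<a\}$. The level $a$ is \textit{low} if the restriction
$$H^{2n+D}(E,E_b)\to H^{2n+D}(\{\cA<a\},E_b)$$
is zero. The \textit{min-max value} $\sigma(\cA)$ is the supremum of the low levels.
\end{definition}

The choice of $b$ does not matter, because the inclusions among the sets $E_b$ are homotopy equivalences. A level below a low level is low.

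\begin{lemma}\label{l:minmax}
Let $\cA$ and $\cA'$ be admissible.
\begin{enumerate}
\item $\sigma(\cQ)=0$.
\item If $\cA\le\cA'+t$ for a constant $t$, then $\sigma(\cA)\le\sigma(\cA')+t$.
\item $\sigma(\cA)$ is a critical value of $\cA$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $a<0$ the inclusion $E_b\subset\{\cQ<a\}$ is a homotopy equivalence, and for $a>0$ the set $\{\cQ<a\}$ contains $E'$. This gives (1). Statement (2) follows from $\{\cA'<a-t\}\subset\{\cA<a\}$. In particular $\sigma=\sigma(\cA)$ is finite.

The norm of the gradient of $\cA$ tends to infinity at infinity, so the Palais--Smale condition holds. If $\sigma$ were a regular value, the inclusion $\{\cA<\sigma-\delta\}\subset\{\cA<\sigma+\delta\}$ would be a homotopy equivalence for small $\delta>0$. Then $\sigma+\delta$ would be low, a contradiction.
\end{proof}

\section{A Lower Bound from Powers of the Euler Class}\label{s:lower}

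Throughout this section $K\subset\R^n$ is a closed, connected, oriented submanifold, and $\xi$ is an oriented subbundle of its normal bundle. We regard the fiber $\xi_x$ as a linear subspace of $\R^n$ and write $\pr_{\xi_x}$ for the orthogonal projection onto it. The Euler class is denoted by $\eu(\xi)\in H^*(K)$.

\begin{definition}
For a real number $c>0$ and an integer $k\ge1$, the \textit{tube} $W=W(K,\xi;c,k)$ is the compact set
$$W=\Big\{x+w : x\in K,\ w\in\R^n,\ |w|\le\frac c2,\ |\pr_{\xi_x}w|\le\frac c{2k}\Big\}.$$
\end{definition}

\begin{theorem}\label{t:lower}
If $\eu(\xi)^{k-1}\neq0$ with coefficients in some field $\F$, then $e(W\times B^n)\ge c$.
\end{theorem}

We first prove a statement about polygons, and then transfer it to the action.

\subsection{Short Polygons}
Take $R$ so large that $W\subset(-R/2,R/2)^n$, and regard $K$ and $W$ as subsets of $T^n$. Let $\Lambda\cong T^n\times\R^D$ be the space of closed polygons $\gamma=(q_j)_{j\in\Z_N}$ in $\R^n$, modulo translation by $R\Z^n$. The length of $\gamma$ is $\len\gamma=\sum_{j\in\Z_N}|d_j|$. Let $\omega\in H^n(\Lambda)$ be the pullback of a generator of $H^n(T^n)$ under $\gamma\mapsto q_N$.

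\begin{lemma}\label{l:polygons}
Assume $\eu(\xi)^{k-1}\ne0$. Then $\omega$ restricts to zero on
$$Y_0=\{\gamma\in\Lambda : \len\gamma<c\text{ and some vertex of }\gamma\text{ is not in }W\}.$$
\end{lemma}

\begin{proof}
Let $X=\{\len\gamma<c\}$. It deformation retracts onto the constant polygons, which form a copy of $T^n$. Let $O$ be a small open tubular neighborhood of $K$ with nearest point projection $\pi$. Put $X'=\{\gamma\in X:q_N\in O\}$, and for $\gamma\in X'$ put $x=x(\gamma)=\pi(q_N)$.

Lift $\gamma\in X'$ to $\R^n$ so that $q_N\in O$. Let $\gamma(t)$, $0\le t\le1$, be its parametrization with constant speed, starting and ending at $q_N$. The point $\gamma(t)$ depends continuously on the polygon. This includes degenerate polygons, since an edge contributes at most its length to $\gamma(t)-q_N$.

Write the normal bundle of $K$ as an orthogonal sum $\eta\oplus\xi$. The oriented bundle $x^*(\eta\oplus\xi^{\oplus k})$ over $X'$ has the section
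$$\zeta(\gamma)=\Big(\pr_{\eta_x}(\gamma(0)-x),\ \big(\pr_{\xi_x}(\gamma(i/k)-x)\big)_{i=0}^{k-1}\Big).$$
Let $\Sigma$ be its zero set. The vector $\gamma(0)-x$ is normal to $K$, so $\gamma(0)=x\in K$ for $\gamma\in\Sigma$. In particular $\Sigma$ is closed in $X$. Every point of a polygon $\gamma\in\Sigma$ is within $c/2$ of $x$, and within $c/(2k)$ of one of the points $\gamma(i/k)$. Hence the whole polygon lies in $W$. We conclude that $Y_0\subset X\setminus\Sigma$.

By Poincar\'e duality there is a class $\alpha$ such that $\alpha\smile\eu(\xi)^{k-1}$ generates the top cohomology of $K$. Let $\Theta$ be the Thom class of $x^*(\eta\oplus\xi^{\oplus k})$, and set
$$\beta=x^*\alpha\smile\zeta^*\Theta\in H^n(X',X'\setminus\Sigma)\cong H^n(X,X\setminus\Sigma).$$
The isomorphism is excision.

We restrict $\beta$ to the constant polygons. At the point $x+v+u\in O$, where $v\in\eta_x$ and $u\in\xi_x$, the section equals $(v,u,\dots,u)$. It is homotopic to $(v,u,0,\dots,0)$ through sections with zero set $K$. So, up to sign, the restriction of $\beta$ is the image of $\alpha\smile\eu(\xi)^{k-1}$ under the Thom isomorphism
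$$H^{\dim K}(K)\cong H^n(T^n,T^n\setminus K).$$
This class has non-zero image in $H^n(T^n)$. It follows that the image of $\beta$ in $H^n(X)$ is a non-zero multiple of $\omega|_X$. Therefore $\omega$ vanishes on $X\setminus\Sigma$, and hence on $Y_0$.
\end{proof}

\subsection{From Polygons to Energy}

\begin{lemma}\label{l:link}
Assume $\eu(\xi)^{k-1}\ne0$. Let $H\ge0$ be a smooth function supported in $(-R/2,R/2)^{2n}$ and equal to $c$ on $W\times B^n$. Let $M\le N$ be a positive integer such that $H/M$ is small. Let $\cB$ be the action of the sequence consisting of $M$ copies of $H/M$ followed by $N-M$ zero functions. Then $\sigma(\cB)\ge cM/N$.
\end{lemma}

\begin{proof}
Put $\lambda=M/c$ and $a=cM/N$. Define $\Phi:E\to T^n\times\R^D$ by
$$\Phi=\Big(p_N+\lambda d_N,\ \big(y_j+\lambda(d_j-d_N)\big)_{1\le j<N}\Big).$$
The closed set $Z=\Phi^{-1}(0)$ is the image in $E$ of the set where $p_j=-\lambda d_j$ for all $j$. The projection $\Pi:E\to\Lambda$ that forgets the $p_j$ maps $Z$ homeomorphically onto $\Lambda$. On $Z$ we have $\cQ\ge0$ and
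\begin{equation}\label{eq:onZ}
\cB=\lambda\sum_{j=1}^N|d_j|^2+\frac1M\sum_{j=1}^MH(q_j,-\lambda d_j).
\end{equation}

We first locate the points of $Z$ where $\cB<a$. If $\len\gamma\ge c$, the first term of (\ref{eq:onZ}) is at least $\lambda c^2/N=a$ by the Cauchy--Schwarz inequality. Suppose instead that all vertices lie in $W$, and let $j\le M$. If $\lambda|d_j|\le1$, then $H(q_j,-\lambda d_j)/M=c/M$. Otherwise $\lambda|d_j|^2>1/\lambda=c/M$. Summing over $j$ gives $\cB\ge c\ge a$. Hence the open set $Y=\Pi(Z\cap\{\cB<a\})$ is contained in $Y_0$, and $\omega|_Y=0$ by Lemma~\ref{l:polygons}.

Let $\tau\in H^{n+D}(E,E\setminus Z)$ be the pullback under $\Phi$ of a generator of the local cohomology of $T^n\times\R^D$ at $0$. Set $\mu=\Pi^*\omega\smile\tau$. Since $E_b\subset E\setminus Z$, the class $\mu$ has an image in $H^{2n+D}(E,E_b)$. We claim that this image is non-zero. On $E'=\{y=d\}$ the map $(q_N,\Phi)$ is
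$$(q_N,p_N,d)\mapsto\Big(q_N,\ p_N-\lambda\sum_{i<N}d_i,\ \Big((1+\lambda)d_j+\lambda\sum_{i<N}d_i\Big)_{j<N}\Big).$$
Its last component is a positive definite linear map of $d$. So the map is a diffeomorphism of $T^n\times T^n\times\R^D$ preserving $\{d=0\}$. Hence $\mu$ restricts to a generator of $H^{2n+D}(E',\{d\ne0\})\cong H^{2n+D}(E',E'\cap E_b)$, which proves the claim.

Finally, let $E^a=\{\cB<a\}$. The open set $V=E^a\cap\Pi^{-1}(Y)$ contains $E^a\cap Z$. By excision,
$$H^*(E^a,E^a\setminus Z)\cong H^*(V,V\setminus Z).$$
The class $\Pi^*\omega$ vanishes on $V$. Therefore $\mu$ vanishes on $(E^a,E^a\setminus Z)$, and hence on $(E^a,E_b)$. So the level $a$ is low.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:lower}]
Suppose $\varphi_F$ displaces $W\times B^n$. Choose a smooth compactly supported $H\ge0$ that equals $c$ on $W\times B^n$ and whose support is displaced by $\varphi_F$. Take $S_1,\dots,S_L$ from Lemma~\ref{l:break}. Choose $R$ so that all supports lie in $(-R/2,R/2)^{2n}$, and extend everything periodically. Let $M$ be so large that $H/M$ is small, and put $N=M+L$. For $0\le s\le1$ let $\cA_s$ be the action of the sequence
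$$\underbrace{sH/M,\dots,sH/M}_{M},\ S_1,\dots,S_L.$$

By (\ref{eq:crit}), the critical points of $\cA_s$ correspond to the fixed points $z=(q_1,p_N)$ of $\varphi_F\circ(\psi_{sH/M})^M$. The map $\psi_{sH/M}$ preserves $\supp H$ and is the identity outside it, while $\varphi_F$ displaces $\supp H$. So these fixed points are exactly the fixed points of $\varphi_F$, and they lie outside $\supp H$. At the corresponding critical point we have $(q_j,p_j)=z$ for $j\le M$, and the terms involving $H$ vanish. Thus the set of critical values of $\cA_s$ does not depend on $s$.

This set has measure zero by Sard's theorem. By Lemma~\ref{l:minmax}, the function $s\mapsto\sigma(\cA_s)$ is continuous and takes its values in this set. Hence $\sigma(\cA_0)=\sigma(\cA_1)$.

We have $\cA_0\le\cQ+\sum_j\max S_j$ and $\cA_1\ge\cB+\sum_j\min S_j$. Lemmas~\ref{l:break}, \ref{l:minmax} and~\ref{l:link} now give
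$$\frac{cM}{M+L}\le\sigma(\cB)\le\sum_{j=1}^L(\max S_j-\min S_j)\le\|F\|.$$
Letting $M\to\infty$ we obtain $\|F\|\ge c$.
\end{proof}

\section{Plane Bundles over Lens Spaces and Their Products}\label{s:lens}

Fix an integer $k\ge2$. For $a\ge2$ let $\Z_a$ act on $\C$ and on $S^{2k-1}\subset\C^k$ by multiplication with the $a$-th roots of unity. Put
$$K_a=S^{2k-1}/\Z_a,\qquad\xi_a=(S^{2k-1}\times\C)/\Z_a.$$
Then $K_a$ is a closed, connected, oriented manifold, and $\xi_a$ is an oriented plane bundle over it.

\begin{proposition}\label{p:bundles}
Let $a_1,\dots,a_r\ge2$, and let $\xi=\xi_{a_1}\times\dots\times\xi_{a_r}$ be the product bundle over $K_{a_1}\times\dots\times K_{a_r}$.
\begin{enumerate}
\item If a prime $\ell$ divides all the $a_i$, then $\eu(\xi)^{k-1}\ne0$ with coefficients in $\F_\ell$.
\item If $\gcd(a_1,\dots,a_r)=1$, then $\xi$ has a smooth nowhere-zero section.
\end{enumerate}
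\end{proposition}

For the second statement we need the following version of the construction of Conner and Floyd~\cite{CF59}. Let $\Gamma=\Z_{a_1}\times\dots\times\Z_{a_r}$ act coordinatewise on $\C^r$.

\begin{lemma}\label{l:degree}
If $\gcd(a_1,\dots,a_r)=1$, there is a $\Gamma$-equivariant map $\vartheta:S^{2r-1}\to S^{2r-1}$ of degree zero.
\end{lemma}

\begin{proof}
Let $m_i$ be the largest divisor of $|\Gamma|$ that is coprime to $a_i$. Choose a positive multiple $b_i$ of $m_i$ with $b_i\equiv1\pmod{a_i}$. The map that keeps the modulus of the $i$-th coordinate and multiplies its argument by $b_i$, for each $i$, is equivariant. Its degree is $b=b_1\cdots b_r$. Every prime fails to divide some $a_i$, so $|\Gamma|$ divides $b$.

The action preserves orientation, and it is free at points with no zero coordinate. Choose a small ball in the sphere whose translates are pairwise disjoint. Modify the map inside this ball by pinching off a sphere and mapping that sphere with degree $-b/|\Gamma|$. Transport the modification to the translates by equivariance. The total degree becomes zero.
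\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:bundles}]
The integral class $\eu(\xi_a)^{k-1}$ generates $H^{2k-2}(K_a;\Z)\cong\Z_a$. If $\ell$ divides $a$, this class is not divisible by $\ell$, so its reduction modulo $\ell$ is non-zero. The class $\eu(\xi)^{k-1}$ is the cross product of the classes $\eu(\xi_{a_i})^{k-1}$. Statement (1) now follows from the K\"unneth formula over $\F_\ell$.

For (2) it is enough to find a $\Gamma$-equivariant map $(S^{2k-1})^r\to S^{2r-1}$. Such a map is a continuous section of unit length, and we can approximate it by a smooth section. The source is a finite free $\Gamma$-CW complex, and we proceed by induction on its skeleta. An equivariant map exists on the vertices. Let $g$ be an equivariant map on the $j$-skeleton. The map $\vartheta$ of Lemma~\ref{l:degree} is null-homotopic, so $\vartheta\circ g$ extends over every $(j+1)$-cell. We extend it over one cell of each orbit, and over the other cells by equivariance.
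\end{proof}

\section{The Displacement Energy of the Product}\label{s:main}

\subsection{Thin Cones}
Fix $k\ge2$ and $n\ge4k+2$. Let $\mathbf v$ be the last basis vector of $\R^n$, and let $h(q)=\langle q,\mathbf v\rangle$ be the height.

By Whitney's theorem, $K_a$ embeds in the sphere $S^{n-2}\times\{1\}\subset\R^{n-1}\times\R$. Its normal bundle in this sphere has rank $m\ge2k+1$. The space of linear injections $\R^2\to\R^m$ is $(m-3)$-connected, and $\dim K_a\le m-2$. So this normal bundle contains a copy of $\xi_a$, which we identify with $\xi_a$.

For $x\in K_a$ let $\nu_x=(T_xK_a)^\perp$, a linear subspace of $\R^n$. Our choices ensure that
\begin{equation}\label{eq:perp}
x,\mathbf v\in\nu_x,\qquad(\xi_a)_x\subset\nu_x,\qquad(\xi_a)_x\perp x,\qquad(\xi_a)_x\perp\mathbf v.
\end{equation}
Choose $\rho>0$ such that the open $2\rho$-neighborhood of $K_a$ in the hyperplane $\{h=1\}$ is a tubular neighborhood. Let $O_a\subset\{h>0\}$ be the open cone over it. For $q\in O_a$ let $x(q)$ be the point of $K_a$ nearest to $q/h(q)$, and let $u(q)$ be the orthogonal projection of $q$ onto $(\xi_a)_{x(q)}$.

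\begin{lemma}\label{l:coords}
\begin{enumerate}
\item If $q\in O_a$ and $w\in\nu_{x(q)}$ is sufficiently short, then $x(q+w)=x(q)$.
\item There is a constant $C_0$ such that $|u(x+w)-\pr_{(\xi_a)_x}w|\le C_0|w|^2$ for all $x\in K_a$ and all sufficiently short $w\in\R^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x=x(q)$. By (\ref{eq:perp}), the fiber of the tubular neighborhood over $x$ is an open ball in $\nu_x\cap\{h=1\}$. The cone over this ball is an open subset of $\nu_x$ that contains $q$. This proves (1).

The smooth map $u$ vanishes on $K_a$ by (\ref{eq:perp}). By (1), it agrees with $\pr_{(\xi_a)_x}$ on a neighborhood of $x$ in $\nu_x$. So its derivative at $x$ is $\pr_{(\xi_a)_x}$, and (2) is Taylor's formula.
\end{proof}

\begin{definition}
For $\varepsilon>0$ the \textit{thin cone} over $K_a$ is
$$\Omega_a(\varepsilon)=\{0\}\cup\{q\in O_a : h(q)\le2,\ \dist(q/h(q),K_a)\le\rho,\ |u(q)|\le\varepsilon\}.$$
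We put $A_a(\varepsilon)=\Omega_a(\varepsilon)\times B^n\subset\R^{2n}$.
\end{definition}

The set $A_a(\varepsilon)$ is compact. Since $u(tq)=tu(q)$ for $t>0$, we have $tA_a(\varepsilon)\subset A_a(\varepsilon)$ for $0\le t\le1$.

\subsection{Products of Large Energy}

\begin{proposition}\label{p:large}
Suppose $\gcd(a_1,\dots,a_r)>1$, where $r\ge1$, and let $0<\theta<1$. For all sufficiently small $\varepsilon$,
$$e\big(A_{a_1}(\varepsilon)\times\dots\times A_{a_r}(\varepsilon)\big)\ge2k\theta\varepsilon.$$
\end{proposition}

\begin{proof}
Let $K=\prod_iK_{a_i}\subset\R^{rn}$, $\xi=\prod_i\xi_{a_i}$ and $c=2k\theta\varepsilon$. Consider the tube $W=W(K,\xi;c,k)$. By Proposition~\ref{p:bundles}(1) and Theorem~\ref{t:lower}, we have $e(W\times B^{rn})\ge c$.

The $i$-th component of a point of $W$ has the form $x+w$, where $x\in K_{a_i}$, $|w|\le k\varepsilon$ and $|\pr_{(\xi_{a_i})_x}w|\le\theta\varepsilon$. For small $\varepsilon$ this point lies in $O_{a_i}$ and satisfies the first two inequalities that define the thin cone. By Lemma~\ref{l:coords}(2) it also satisfies
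$$|u(x+w)|\le\theta\varepsilon+C_0k^2\varepsilon^2\le\varepsilon.$$
Thus $W\subset\prod_i\Omega_{a_i}(\varepsilon)$. Since $B^{rn}\subset(B^n)^r$, the product in the statement contains $W\times B^{rn}$.
\end{proof}

\subsection{Products of Small Energy}
The bound in the next proposition does not involve $k$.

\begin{proposition}\label{p:small}
Suppose $\gcd(a_1,\dots,a_r)=1$. For every $\varepsilon>0$,
$$e\big(A_{a_1}(\varepsilon)\times\dots\times A_{a_r}(\varepsilon)\big)\le4r\varepsilon.$$
\end{proposition}

\begin{proof}
Write $\Omega=\prod_i\Omega_{a_i}(\varepsilon)$ and $A=\Omega\times(B^n)^r$. In this proof $q=(q_1,\dots,q_r)$ and $p=(p_1,\dots,p_r)$ denote points of $(\R^n)^r$. Fix $\delta>0$.

Let $s=(s_1,\dots,s_r)$ be the section given by Proposition~\ref{p:bundles}(2). Each $s_i$ is a function on the whole product $\prod_jK_{a_j}$. After multiplying $s$ by a smooth positive function we may assume that
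$$1<\max_i|s_i|\le1+\delta$$
everywhere. On $\prod_iO_{a_i}$ define
$$G(q)=\sum_{i=1}^r\big\langle s_i(x(q_1),\dots,x(q_r)),\,q_i\big\rangle.$$
In the $i$-th inner product we may replace the vector $q_i$ by its projection $u(q_i)$. Hence $|G|\le G_0:=(1+\delta)r\varepsilon$ at the points of $\Omega$ where $G$ is defined.

By Lemma~\ref{l:coords}(1), the derivative of $G$ in the $i$-th variable along a vector $w\in\nu_{x(q_i)}$ is $\langle s_i,w\rangle$. By (\ref{eq:perp}), this derivative is zero for $w=\mathbf v$.

We now modify $G$ near the tips of the cones. Choose smooth non-decreasing functions $\chi$ and $\kappa$ on $\R$ such that
$$\chi=0\text{ on }(-\infty,\delta],\qquad\chi=1\text{ on }[2\delta,\infty),\qquad\kappa(t)=2t\text{ for }t\le2\delta,\qquad\kappa\le5\delta.$$
Set
$$f(q)=(G(q)+G_0)\prod_{i=1}^r\chi(h(q_i))+\sum_{i=1}^r\kappa(h(q_i)),$$
where the first term is taken to be zero if some $h(q_i)<\delta$. The function $f$ is smooth on the open neighborhood $\prod_i(O_{a_i}\cup\{h<\delta\})$ of $\Omega$. On $\Omega$ we have
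\begin{equation}\label{eq:range}
0\le f\le2G_0+5r\delta.
\end{equation}

We claim that at every $q\in\Omega$ there is an index $i$ with $|\nabla_{q_i}f|>1$. Assume first that $h(q_i)\le2\delta$ for some $i$, and differentiate in the $i$-th variable along $\mathbf v$. The first term of $f$ either vanishes near $q$, or has non-negative derivative because the derivative of $G$ is zero, $G+G_0\ge0$ and $\chi'\ge0$. The second term has derivative $2$. This proves the claim in the first case.

Assume next that $h(q_i)>2\delta$ for all $i$. Near $q$ the product of the cut-offs equals $1$. Choose $i$ with $|s_i|>1$, and differentiate in the $i$-th variable along the unit vector $s_i/|s_i|$. The height is constant in this direction by (\ref{eq:perp}). So the derivative of $f$ is $|s_i|>1$, and the claim is proved.

The flow of the Hamiltonian $2f(q)$ is $(q,p)\mapsto(q,p-2t\nabla f(q))$. By the claim, at time one it moves some component $p_i$ of each point of $A$ by more than $2$, hence out of $B^n$. So it displaces $A$.

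It remains to cut off. Multiply $2f$ by a compactly supported function with values in $[0,1]$ that equals $1$ near the set swept out by $A$. By (\ref{eq:range}) we can take its support inside the region where $-\delta<f<2G_0+5r\delta+\delta$. The new Hamiltonian still displaces $A$, and its norm is at most
$$4(1+\delta)r\varepsilon+(10r+4)\delta.$$
Letting $\delta\to0$ finishes the proof.
\end{proof}

\subsection{Proofs of the Main Theorems}

\begin{lemma}\label{l:smooth}
Let $A\subset\R^{2n}$ be a non-empty compact set with $tA\subset A$ for $0\le t\le1$. Then $A$ is the intersection of a decreasing sequence of star-shaped domains.
\end{lemma}

\begin{proof}
The function $z\mapsto\max\{t\ge0:tz\in A\}$ on the unit sphere is upper semicontinuous. So it is the pointwise limit of a decreasing sequence of smooth positive functions $g_j$. Take the domains $\{tz:|z|=1,\ 0\le t\le g_j(z)\}$.
\end{proof}

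\begin{proof}[Proof of Theorem~\ref{t:many}]
Put $k=2rC+1$, so that $n\ge4k+2$. Assign distinct primes to the maximal faces of $\Delta$. Let $a_i$ be the product of the primes of the maximal faces that contain $i$. Then $a_i\ge2$, and a non-empty set $I$ belongs to $\Delta$ if and only if $\gcd(a_i:i\in I)>1$.

Choose $\theta<1$ with $2k\theta>4rC$. Take $\varepsilon$ so small that Proposition~\ref{p:large} applies to every face of $\Delta$. Choose $t$ with
$$4r\varepsilon<t<2k\theta\varepsilon/C.$$
By Propositions~\ref{p:large} and~\ref{p:small}, the energy of $\prod_{i\in I}A_{a_i}(\varepsilon)$ is greater than $Ct$ if $I\in\Delta$, and less than $t$ if $I\notin\Delta$.

Use Lemma~\ref{l:smooth} to replace each $A_{a_i}(\varepsilon)$ by a star-shaped domain that contains it and lies in a small neighborhood of it. The lower bounds persist by monotonicity. The finitely many upper bounds persist if the neighborhoods are small enough. Finally, multiply all the domains by $t^{-1/2}$.
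\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:two}]
Apply Theorem~\ref{t:many} with $r=2$ and with $\Delta$ consisting of two vertices and no edge.
\end{proof}

\para{Remark}
The drop in energy is not caused by the extra room in the product. In Proposition~\ref{p:large} we may replace $K$ by $K\times\{0\}\subset\R^{rn}\times\R^m$ and keep the same bundle $\xi$. It follows that the domains $U$ and $V$ of Theorem~\ref{t:two} still have energy greater than $C$ after multiplication by a sufficiently large ball in $\R^{2m}$, for any $m$.

\section{Discussion}

\subsection{The Size of the Examples}
The smallest counterexample to the equality in Question~\ref{q:main} that our estimates provide has $k=5$. Its factors lie in $\R^{44}$ and are built from $\R P^9$ and $S^9/\Z_3$. We have not tried to optimize the dimension or the constants. The energy of the first factor is detected in characteristic~2 and that of the second in characteristic~3. For the role of the coefficients in Hamiltonian Floer theory on closed manifolds, see Kawamoto and Shelukhin~\cite{KS24}.

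\subsection{Open Questions}
Our construction leaves three natural questions unanswered. First, is there a constant $C_n$ with $\min\{e(U),e(V)\}\le C_n\,e(U\times V)$ for all star-shaped domains $U,V\subset\R^{2n}$? Theorem~\ref{t:two} shows that such a constant must grow at least linearly in $n$. Our method cannot give more, since the number of non-zero powers of an Euler class is bounded by the dimension.

Second, is $e(U\times U)=e(U)$ for every star-shaped domain $U$? Our factors are necessarily different, because Proposition~\ref{p:large} gives the same lower bound for all powers of one thin cone.

Third, does the product formula hold for star-shaped domains in $\R^4$? There is no room in this dimension for the bundles that we use.

\end{document}
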